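\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Ex}{\mathop{\mathbb E}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Norm}{\operatorname N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
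\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\eps}{\varepsilon}

\title{Higher Reciprocity, Selmer Towers, and a Logarithmic Saving\\
for Ranks of Quadratic Twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be any elliptic curve over $\Q$. We prove that the number of
squarefree $|d|\le X$ for which the twist $E^d$ has $2^\infty$-Selmer corank
at least two is
\[
 O_E\bigl(X/(\log X)^c\bigr),
\]
with an absolute constant $c>0$. The best earlier bound, due to Smith, was
$X\exp(-c\sqrt{\log\log\log X})$, under a hypothesis on the $2$-torsion.
More precisely, among twists with exactly $r$ prime factors, all but a
proportion $O_E(e^{-cr})$ have a Selmer tower that reaches its minimal rank
by level $2^r$. This holds uniformly for $r\le2\log\log X$, including fixed
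$r$. The proof uses Fox derivatives, global reciprocity, and a bilinear
sieve, and does not invoke Smith's theorems. We apply the result to the
classical and the $3/5$ congruent number problems.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $E/\Q$ be an elliptic curve. For squarefree $d$, write $E^d$ for its
twist by $\Q(\sqrt d)$. By Cassels \cite{Cassels},
\begin{equation}\label{eq:tower}
 \Sel_{2^\infty}(E^d)\simeq(\Q_2/\Z_2)^{s(E^d)}\oplus H_d\oplus H_d
\end{equation}
with $H_d$ finite, and the corank $s(E^d)$ bounds the rank of $E^d(\Q)$.
The classical congruent number problem concerns the twists of $y^2=x^3-x$.
Its variant for an angle of cosine $3/5$ concerns the twists
\[
 A_m:y^2=x(x-m)(x+4m).
\]

Goldfeld \cite{Goldfeld} conjectured that half of the twists of $E$ have
analytic rank zero and half have analytic rank one. Heath-Brown \cite{HB}
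and Kane \cite{Kane} found the distribution of the $2$-Selmer group in
families with full rational $2$-torsion. Smith \cite{SmithI,SmithII} was the
first to control the whole tower. Under a hypothesis on $E[2]$ and the
$2$-isogenies of $E$, he proved
\begin{equation}\label{eq:smith}
 \#\{|d|\le X:s(E^d)\ge2\}\ll X\exp\bigl(-c\sqrt{\log\log\log X}\bigr);
\end{equation}
see \cite[Remark 1.3]{SmithI}. He later obtained the bound $o(X)$ for every
$E$ \cite{SmithBSD}. The true order is expected to be $X^{3/4+o(1)}$
\cite{PPVW}. Koymans and Smith \cite{KS} developed a trilinear large sieve
that gives much stronger savings for the first Cassels--Tate pairing.

For twists with few prime factors, the pairings have mainly been studied one
level at a time. Lei and Xu \cite{LX} computed the ordinary Cassels matrices
of $A_m$ in families with several auxiliary primes, and evaluated the next
pairing on certain loci. They ask about the later pairings, and about
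distributions when several primes vary together. That question is the
starting point of this paper.

We let all the prime factors vary, and follow the tower through a number of
levels proportional to the number of primes. Our first theorem replaces the
saving in \eqref{eq:smith} by a power of $\log X$, for every curve.

\begin{theorem}\label{thm:A}
There is an absolute constant $c>0$ such that, for every elliptic curve
$E/\Q$ and all $X\ge16$,
\[
 \#\{d\text{ squarefree}:|d|\le X,\ s(E^d)\ge2\}\ll_E\frac X{(\log X)^c}.
\]
In particular, the same bound holds for the twists of rank at least two.
\end{theorem}

This follows from a statement for each number of prime factors. Put
\[
 \Pi_r(X)=\frac X{\log X}\frac{(\log\log X)^{r-1}}{(r-1)!}.
\]
For large $X$ and $r\le2\log\log X$, the Sathe--Selberg theorem shows that
this is the order of magnitude of the number of squarefree $|d|\le X$ with
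$r$ prime factors.

\begin{theorem}\label{thm:B}
There is an absolute constant $c>0$ with the following property. Let $E/\Q$
be an elliptic curve, $X\ge16$, and $1\le r\le2\log\log X$. The number of
squarefree $|d|\le X$ with exactly $r$ prime factors for which
$\Sel_{2^\infty}(E^d)$ contains $(\Z/2^r\Z)^2$ is
\[
 O_E\bigl(e^{-cr}\,\Pi_r(X)\bigr).
\]
For all other such $d$, one has $s(E^d)\le1$ and $2^{r-1}H_d=0$ in
\eqref{eq:tower}.
\end{theorem}

The model of \cite{BKLPR} gives this event a probability of order $2^{-r}$.
Thus exponential decay is the expected shape, although our value of $c$ is
very small. For the applications, let $\mathcal D(t)$ be the number of
representations of $t$ by $x^2+2y^2+40z^2$ minus the number by
$x^2+8y^2+10z^2$. This is the representation defect of \cite{LX}.

\begin{corollary}\label{cor:C}
Let $c$ be as in Theorem~\ref{thm:A}.
\begin{enumerate}
\item For every $E/\Q$ and $i\in\{0,1\}$, the number of squarefree $|d|\le X$
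with $s(E^d)=i$ is $6X/\pi^2+O_E(X/(\log X)^c)$.
\item Only $O(X/(\log X)^c)$ squarefree $n\le X$ with $n\equiv1,2,3\pmod8$
are congruent numbers.
\item For all but $O(X/(\log X)^c)$ positive squarefree $t\le X$ with
$t\equiv3\pmod8$ and $5\nmid t$, the integer $10t$ is not $3/5$ congruent,
and $\mathcal D(t)\ne0$.
\end{enumerate}
\end{corollary}

OpenAI \cite{OpenAI} has announced that $s(E)\le1$ forces the analytic and
Mordell--Weil ranks to equal $s(E)$. With that converse, part (1) becomes
Goldfeld's conjecture with error term $O_E(X/(\log X)^c)$. We do not use it.
The only converse theorem used here is that of Burungale and Tian \cite{BT},
and it enters only in the assertion $\mathcal D(t)\ne0$.

Section~\ref{sec:lattices} attaches to two Selmer classes a lattice and a
vector recording their ramification. Section~\ref{sec:free} constructs a
presentation of the relevant Galois group and proves the bilinear estimate.
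Section~\ref{sec:ordinary} bounds the probability that a given vector
survives ordinary descent. Section~\ref{sec:higher} shows that each further
level halves this probability, and Section~\ref{sec:towers} completes the
proofs.

Several ideas are due to Smith: comparing twists over a product of sets of
primes, varying primes at which the classes are unramified modulo $2$ together
with two distinguished primes, reducing to a bilinear sum, and using favored
modules. The presentation is modeled on Koch's \cite{Koch}, and its use with
Fox derivatives comes from arithmetic topology \cite{Morishita}. The
Cauchy--Schwarz step is that of Babai, Nisan, and Szegedy \cite{BNS}.

The new point is that the entire descent matrix, modulo $2^j$, is a sum of
terms each of which omits one of $j+2$ chosen primes. Survival to level $j$
is therefore a condition that Cauchy--Schwarz can remove. What remains is a
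character sum over a field of degree only $O(2^j)$, and this allows $j$ to be
as large as a constant times $\log\log X$. We prove upper bounds only. We do
not recover Smith's exact distribution of the tower, and we obtain nothing
for prime twists.

Throughout, $G=\Gal(\overline\Q/\Q)$, $G_v$ is a decomposition group at $v$,
and $N_E$ is the conductor of $E$. We write $\chi_d=1-2\eps_d$ for the
character of $\Q(\sqrt d)$, with $\eps_d\in\{0,1\}$, and $W^d$ for a module
$W$ twisted by $\chi_d$. Cocycles are continuous, and $\partial u(g)=gu-u$.
The letters $C,c$ denote positive absolute constants, and $C_E$ a constant
depending on $E$; their values may change between occurrences. Finally,
$\cL=\log\log X$, and $\omega(d)$ is the number of prime factors of $d$.

\section{Selmer cocycles and favored lattices}\label{sec:lattices}

We regard two Selmer classes as one cocycle with values in a lattice of rank
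four. A suitable choice of this lattice lets us treat all curves together,
whatever their isogenies.

\subsection{Local conditions}

Let $T_E$ be the $2$-adic Tate module and $V=T_E\otimes\Q_2$. Since
$\End_\Q(E)=\Z$, the representation $V$ is absolutely irreducible
\cite{Faltings}. Hence the image $\mathcal O$ of $\Z_2[G]$ in $\End V$
contains $2^{j_0}\End T_E$ for some $j_0\ge0$. A \emph{lattice} always means
a $G$-stable $\Z_2$-lattice of full rank in $V$ or in
$V^2=V\otimes\Q_2^2$. The group $\GL_2(\Q_2)$ permutes the lattices in $V^2$.

The group $\Sel_{2^\infty}(E^d)$ consists of the classes in
$H^1(G,(V/T_E)^d)$ that come, at every place $v$, from the Kummer image
$H^1_f(\Q_v,V^d)$. This image is zero for $v\ne2$, and it is isotropic for
the local Tate pairing at $2$. For a lattice $Y$, call a cocycle $G_v\to Y^d$
a \emph{Kummer cocycle} if the class of each of its components lies in
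$H^1_f(\Q_v,V^d)$. Let $\cS_j(Y,d)$ be the set of cocycles
\[
 z:G\longrightarrow(Y/2^jY)^d
\]
that vanish on inertia outside $2N_Ed\infty$ and whose restriction to each
$G_v$ with $v\mid2N_Ed\infty$ is the reduction of a Kummer cocycle. This set
does not depend on the choice of the $G_v$.

For odd $p$, choose a Frobenius $\sigma_p$ and an inertia element $\tau_p$ in
$G_p$ that generate the tame quotient, subject to the single relation
$\sigma_p\tau_p\sigma_p^{-1}=\tau_p^p$. If $p\mid d$ and $p\nmid2N_E$, then
$\tau_p$ acts on $V^d$ by $-1$. A Kummer cocycle $z$ at $p$ is a coboundary
over $\Q_2$, so $z=\partial(-z(\tau_p)/2)$. In terms of the untwisted action,
\begin{equation}\label{eq:local}
 z(\sigma_p)=\tfrac12\bigl(1-\chi_d(\sigma_p)\sigma_p\bigr)z(\tau_p).
\end{equation}

\subsection{Favored lattices}

For a lattice $Y$ put
\[
 h_g(Y)=\dim_{\F_2}(Y/2Y)^g,\qquad h(Y)=\int_Gh_g(Y)\,dg,
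\]
using Haar probability measure. Call $Y$ \emph{favored} if it maximizes $h$
among the lattices in the same space. Call a lattice in $V^2$ \emph{split} if
some $\GL_2(\Q_2)$-translate of it has the form $T_1\oplus T_2$.

\begin{lemma}\label{lem:split}
Every favored lattice $Z\subset V^2$ is split.
\end{lemma}

\begin{proof}
For a $G$-equivariant surjection $\pi:V^2\to V$ and $g\in G$,
\begin{equation}\label{eq:additive}
 h_g(Z)\le h_g(Z\cap\ker\pi)+h_g(\pi Z).
\end{equation}
Since $h(Z)\ge2h(T)$ for every lattice $T\subset V$, both lattices on the
right are favored, and equality holds for every $g$.

Suppose that $Z$ is stable under a rank one idempotent of $\End V$. Then
$Z=(e_1\otimes L_1)\oplus(e_2\otimes L_2)$ for a basis $e_1,e_2$ of $V$ and
$\Z_2$-lattices $L_i\subset\Q_2^2$. A basis of $\Q_2^2$ adapted to both $L_1$
and $L_2$ splits $Z$.

Let $\iota$ be complex conjugation. If $\iota$ is trivial on $T/2T$ for every
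favored $T\subset V$, then $h_\iota(Z)=4$. Thus $Z$ is stable under
$(1+\iota)/2$, and is split. We may therefore assume that $\iota$ is
nontrivial on $T/2T$ for some favored $T$. Then $h(T)<2$, so $G$ acts
nontrivially modulo $2$ on every lattice in $V$. If $T/2T$ is irreducible,
$G$ acts on it through all of $\GL_2(\F_2)$. In that case
$\mathcal O=\End T$ contains a rank one idempotent, and we are done.

In the remaining case, choose a basis $e_1,e_2$ of $T$ interchanged by
$\iota$. The unique stable sublattice of index two is
$T'=\langle e_1+e_2,e_1-e_2\rangle$, and $\iota$ is trivial on $T'/2T'$. As
$G$ is nontrivial on $T'/2T'$, the only maximal sublattice of $T'$ is $2T$.
The lattices in $V$ therefore form the chain
$\cdots\supset T\supset T'\supset2T\supset\cdots$.

Let $Y$ be minimal among split lattices containing $Z$. We may write
$Y=Y_1\oplus Y_2$ with $Y_i\in\{T,T'\}$. Suppose $Z\ne Y$. The maximal
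sublattices of $Y$ correspond to the three lines in its quotient $\F_2^2$.
The two coordinate lines give split lattices, and so does the diagonal if
$Y_1=Y_2$. By minimality we may assume $Y=T\oplus T'$, with $Z$ projecting
onto both factors. Goursat's lemma gives
\[
 T/(Z\cap T)\simeq T'/(Z\cap T')\ne0.
\]
If these quotients have order at least four, then $T/2T\simeq T'/2T'$,
contrary to the action of $\iota$. If they have order two, equality in
\eqref{eq:additive} for the two projections gives $h_\iota(Z)=2h_\iota(T)=2$
and $h_\iota(Z)=2h_\iota(T')=4$. Hence $Z=Y$.
\end{proof}

Let $Z\subset V^2$ be favored. Call $z\in\cS_j(Z,d)$ \emph{minimal} if no
cocycle cohomologous to it in $(V^2/2^jZ)^d$ takes values in $Z'/2^jZ$ for a
favored lattice $Z'$ with $2Z\subset Z'\subsetneq Z$.

\begin{lemma}\label{lem:minimal}
There is a finite set $\mathcal Z$ of favored lattices $T_1\oplus T_2$,
depending only on $E$, with the following property. If $j\ge1$ and
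$\Sel_{2^\infty}(E^d)$ contains $(\Z/2^{j+j_0}\Z)^2$, then $\cS_j(Z,d)$ has a
minimal element for some $Z\in\mathcal Z$.
\end{lemma}

\begin{proof}
For any lattice $Z\subset V^2$, one has $\End(T_E)Z=T_E\otimes L_Z$ for some
$L_Z\subset\Q_2^2$, and
\[
 2^{j_0}T_E\otimes L_Z\subset Z\subset T_E\otimes L_Z.
\]
So there are finitely many lattices up to $\GL_2(\Q_2)$. By
Lemma~\ref{lem:split}, we can take $\mathcal Z$ to represent the favored ones.

Two generators of the given subgroup define a cocycle
$z_0:G\to(V^2/T_E^2)^d$ with finite image. Among the favored $Z\supset T_E^2$
for which some cocycle cohomologous to $z_0$ takes values in $Z/T_E^2$,
choose one of least index, and replace $z_0$ by that cocycle. Every primitive
combination of the two components has order $2^{j+j_0}$ in cohomology. Hence
$L_Z\supset2^{-j-j_0}\Z_2^2$, and $2^jZ\supset T_E^2$.

At each place, $z_0$ lifts to a cocycle with values in $(V^2)^d$ and class in
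$(H^1_f)^2$. This lift necessarily takes values in $Z$. Thus $z_0$ modulo
$2^jZ$ lies in $\cS_j(Z,d)$, and it is minimal by the choice of $Z$. Finally,
move $Z$ into $\mathcal Z$ by $\GL_2(\Q_2)$.
\end{proof}

\subsection{Ramification vectors}

From now on, fix $Z=T_1\oplus T_2\in\mathcal Z$. Let $K$ be the field cut out
by $Z/4Z$, and put
\[
 M=Z/2Z,\qquad\Gamma=\Gal(K/\Q),\qquad\delta=96^{-2}.
\]
Then $|M|=16$ and $|\Gamma|\le1/\delta$. Choose the groups $G_p$ so that, for
$p\nmid2N_E$, the image of $\sigma_p$ lies in a fixed set of representatives
for the conjugacy classes of $\Gamma$.

Write $d=mp_1\cdots p_r$ with primes $p_a\nmid2N_E$. Let $g_a\in\Gamma$ be the
image of $\sigma_{p_a}$, and let $S$ be the set of places dividing
$2N_Em\infty$. Call this factorization \emph{separating} if both of the
following hold.
\begin{itemize}
\item Every conjugacy class of $\Gamma$ contains some $g_a$.
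\item Every nontrivial quadratic character of $G_K$ unramified outside $S$ is
nontrivial at a prime above some $p_a$ with $g_a=1$.
\end{itemize}

The \emph{ramification vector} of $z\in\cS_j(Z,d)$ is $\bv=(v_a)$, where
$v_a=z(\tau_{p_a})\bmod2Z$. By \eqref{eq:local} it lies in $\prod_aM^{g_a}$.
For any $\bv$ in this product, let $M(\bv)$ be the span of the elements
$gv_a-v_b$, for $g\in\Gamma$ and all $a,b$. It is a submodule of $M$; let
$Z(\bv)\subset Z$ be its inverse image. Call $\bv$ \emph{admissible} if, with
$Z'=Z(\bv)$:
\begin{enumerate}
\item[(a)] whenever $g_a=g_b$, the element $v_a-v_b$ lies in the image of
$(Z'/2Z')^{g_a}$;
\item[(b)] either $Z'=Z$ or $h(Z')\le h(Z)-\delta$.
\end{enumerate}

\begin{proposition}\label{prop:admissible}
If the factorization is separating and $j\ge2$, then the ramification vector
of a minimal $z\in\cS_j(Z,d)$ is admissible.
\end{proposition}

\begin{proof}
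Choose $u\in\frac12Z$ such that $2u$ lifts $z(\tau_{p_1})$, and put
$z^*=z+\partial u$. By the definition of $Z'$,
\[
 z^*(\tau_{p_a})=z(\tau_{p_a})-z(\tau_{p_1})\in Z'/2^jZ,\qquad
 2z^*(g)\in Z'/2^jZ\quad(g\in G).
\]
Thus $\kappa=2z^*\bmod2Z'$ is a cocycle with values in $Z'/2Z'$, on which $G$
acts through $\Gamma$. On $G_{p_a}$, the cocycle $z^*$ lifts to
$\partial(-u_a/2)$ for some $u_a\in Z'$ lifting $z^*(\tau_{p_a})$. Hence
$\kappa=\partial u_a$ on $G_{p_a}$.

It follows that $\kappa|_{G_K}$ is a homomorphism that is unramified outside
$S$ and trivial at all primes above the $p_a$. By separation it vanishes, so
$\kappa$ is a cocycle of $\Gamma$. If $g_a=g_b$, we obtain
$(g_a-1)(u_a-u_b)\in2Z'$. This is (a).

By separation again, $\kappa$ is a coboundary on every cyclic subgroup of
$\Gamma$. Suppose that $Z'$ is favored. By Lemma~\ref{lem:split}, $Z'/2Z'$ is
a sum of two modules of dimension two. Each component of $\kappa$ vanishes on
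the kernel of the corresponding action, and so comes from a subgroup of
$\GL_2(\F_2)$. Such a group has cyclic Sylow $2$-subgroups, so
$\kappa=\partial u'$ for some $u'\in Z'$. Then $z^*-\partial(u'/2)$ takes
values in $Z'/2^jZ$, and minimality gives $Z'=Z$. If $Z'$ is not favored,
then $h(Z)-h(Z')$ is a positive multiple of $1/|\Gamma|$. This proves (b).
\end{proof}

\section{Free presentations and bilinear sums}\label{sec:free}

To compare different twists, we describe their cocycles on one free group.
It is essential that the number of auxiliary generators and relations does
not depend on how many primes are allowed to vary.

\subsection{A presentation with few relations}

Let $S$ be a finite set of places containing those dividing $2N_E\infty$, and
let $\cP$ be a finite set of primes outside $S$. Let $\cG$ be the Galois group
over $\Q$ of the maximal pro-$2$ extension of $K$ unramified outside
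$S\cup\cP$. If $d$ is supported on $S\cup\cP$, then $\chi_d$, the action on
$Z$, and the elements of $\cS_j(Z,d)$ all factor through $\cG$. We use the
standard local and global duality theorems from
\cite[Chapters VII--VIII]{NSW}.

\begin{proposition}\label{prop:presentation}
For some $\nu\le C|S|+C_E$, the free profinite group $\cF$ on generators
$\gamma_1,\ldots,\gamma_\nu$ and $t_p$ \textup($p\in\cP$\textup) has a
surjection onto $\cG$, with $t_p\mapsto\tau_p$ and the following property.
Let $y_p\in\cF$ lift $\sigma_p$, and put $\fr_p=y_pt_py_p^{-1}t_p^{-p}$. There
is a set $\mathcal R$ of at most $C\nu$ elements of the kernel such that a
cocycle on $\cF$, with values in a finite $2$-primary $\cG$-module, factors
through $\cG$ if and only if it vanishes on $\mathcal R$ and on all $\fr_p$.
\end{proposition}

For a cocycle $z$ on $\cF$ with values in a $\cG$-module, direct expansion
gives
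\begin{equation}\label{eq:relator}
 z(\fr_p)=
 \begin{cases}
 (\sigma_p-p)z(t_p),&\text{if $\tau_p$ acts by }1,\\
 2z(y_p)+(\sigma_p-1)z(t_p),&\text{if $\tau_p$ acts by }-1.
 \end{cases}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:presentation}]
Let $\mathcal N\subset\cG$ be the closed normal subgroup generated by the
$\tau_p$, $p\in\cP$. It is pro-$2$. By Kummer theory, $\cG/\mathcal N$ is
generated by at most
$|\Gamma|+|\Gamma||S|+\dim\operatorname{Cl}(K)[2]$ elements. Map the
$\gamma_i$ to lifts of these. The conjugates of the $\tau_p$ by the image of
$\cF$ generate the Frattini quotient of $\mathcal N$, and hence $\mathcal N$
itself. So $\cF\to\cG$ is onto.

Let $\cF_1$ be the quotient of $\cF$ by the relations $\fr_p$, and put
$R=\ker(\cF_1\to\cG)$. A simple $2$-primary $\cG$-module $W$ is an
$\F_2[\Gamma]$-module. Consider the exact sequence
\[
 0\to H^1(\cG,W)\to H^1(\cF_1,W)\to\Hom_\cG(R,W)\to H^2(\cG,W)\to H^2(\cF_1,W).
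\]
Put $b=\sum_{p\in\cP}\dim W^{\sigma_p}$. By \eqref{eq:relator},
\[
 \dim H^1(\cF_1,W)\le\nu\dim W+b.
\]

Let $G'$ be the Galois group of the maximal extension of $\Q$ unramified
outside $S\cup\cP$. The kernel of $G'\to\cG$ has no quotient of order two, so
inflation is bijective on $H^1$ and injective on $H^2$. Since $S$ contains a
finite place, Poitou--Tate duality shows that
\[
 H^2(G',W)\longrightarrow\bigoplus_{p\in\cP}H^2(G_p,W)
\]
is onto. Its target has dimension $b$; let $b'$ be the dimension of its
kernel. The global Euler characteristic formula gives
\[
 \dim H^1(\cG,W)\ge\dim H^2(G',W)=b+b'.
\]
For $p\in\cP$, the map $G_p\to\cG$ is tame and therefore lifts to $\cF_1$.
So the kernel of $H^2(\cG,W)\to H^2(\cF_1,W)$ has dimension at most $b'$.
Together these bounds give $\dim\Hom_\cG(R,W)\le\nu\dim W$.

Choose $\mathcal R$ so that no nonzero element of any $\Hom_\cG(R,W)$, with
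$W$ simple, vanishes on it. At most $|\Gamma|\nu$ elements are needed. A
cocycle vanishing on the $\fr_p$ restricts to an equivariant homomorphism on
$R$. If this homomorphism is nonzero, its image has a simple quotient, so it
cannot vanish on $\mathcal R$. The converse is clear.
\end{proof}

Each $G_v$ has a bounded number of topological generators. Let
$\cH\subset\cF$ consist of $\mathcal R$ and of lifts of the images of such
generators, for all $v\in S$. Then
\begin{equation}\label{eq:H}
 |\cH|\le C|S|+C_E.
\end{equation}

For a generator $\xi$ of $\cF$, the \emph{Fox derivative}
$D_\xi:\cF\to\Z_2[[\cG]]$ is the cocycle equal to $1$ on $\xi$ and to $0$ on
the other generators. A cocycle on $\cF$ with values in a pro-$2$
$\cG$-module may be prescribed arbitrarily on the generators, and is then given
by
\begin{equation}\label{eq:fox}
 z(f)=\sum_\xi D_\xi(f)z(\xi).
\end{equation}

\subsection{The bilinear estimate}

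Let $L/\Q$ be Galois of degree $n$ and discriminant $D_L$, with group $\Delta$
a quotient of $\cG$. Let $\cP_0$ be the set of primes of $\cP$ that ramify in
$L$. Fix $\sigma,\sigma'\in\Delta$ and $P,Q\ge2$. Let
$\mathcal A\subset(P,2P]$ and $\mathcal B\subset(Q,2Q]$ be disjoint subsets of
$\cP\setminus\cP_0$, with $\sigma_p\mapsto\sigma$ for $p\in\mathcal A$ and
$\sigma_q\mapsto\sigma'$ for $q\in\mathcal B$.

\begin{proposition}\label{prop:bilinear}
Assume $|D_L|\le Q^{3n^2}$. Let $W$ be a finite $\F_2[\Delta]$-module, let
$u\in W^{\sigma'}$, and let $\lambda:W\to\F_2$ be a $\sigma$-invariant linear
form that is not identically zero on $\Delta u$. For $q\in\mathcal B$, let
$c_q:\cF\to W$ be a cocycle with $c_q(t_q)=u$ and $c_q(t_\ell)=0$ for
$\ell\ne q$. If $|\alpha_p|,|\beta_q|\le1$, then
\[
 \Bigl|\sum_{p\in\mathcal A}\sum_{q\in\mathcal B}
 \alpha_p\beta_q(-1)^{\lambda(c_q(y_p))}\Bigr|
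 \le|W|^{|\cH|+|\cP_0|}\,(Cn^3\log PQ)^{n+1}\,
 \frac{PQ}{\min(P,Q)^{c/n^3}}.
\]
\end{proposition}

\begin{proof}
We first replace the cocycles by Hecke characters. The rest is the usual
argument with a large sieve and a high moment, as in \cite{FIMR} and
\cite[Section 5]{SmithI}.

\emph{Passage to characters.}
Partition $\mathcal B$ according to the values of $c_q$ on $\cH$ and on the
$\fr_\ell$ with $\ell\in\cP_0$. There are at most $|W|^{|\cH|+|\cP_0|}$
parts. Restrict to one part, and fix $q_0$ in it. By \eqref{eq:relator} and
Proposition~\ref{prop:presentation}, $c_q+c_{q_0}$ is a cocycle of $\cG$. It
vanishes on $G_v$ for $v\in S$, and on $\tau_\ell$ for $\ell\ne q,q_0$.

Put $F=L^{\langle\sigma\rangle}$. Since $\lambda$ is $\sigma$-invariant,
\[
 \psi_q=(-1)^{\lambda\circ(c_q+c_{q_0})}
\]
is a character of $G_F$. Its restriction to $G_L$ is unramified outside
$qq_0$. For $q\ne q'$, the character $\psi_q\psi_{q'}$ takes the value
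$(-1)^{\lambda(gu)}$ on $g\tau_qg^{-1}$, and so is nontrivial. Its conductor
$\mathfrak f$ satisfies
$|D_F|\Norm\mathfrak f\le D_L^2(qq')^n\le Q^{Cn^2}$.

Each $p\in\mathcal A$ has $G_p\subset G_F$, and so determines a prime
$\mathfrak p$ of $F$ of norm $p$. The summand equals
$\alpha'_p\beta_q\psi_q(\mathfrak p)$, where
$\alpha_p'=\alpha_p(-1)^{\lambda(c_{q_0}(y_p))}$.

\emph{A large sieve.}
Set $\psi_q(\fn)=0$ unless the ideal $\fn$ is prime to $D_Lq_0q$. For a
nontrivial primitive character $\psi$ of conductor $\mathfrak f$, the
convexity bound of Rademacher \cite{Rademacher} gives
\[
 |L(\tfrac12+it,\psi)|\le
 C^n\bigl(|D_F|\Norm\mathfrak f\,(2+|t|)^n\bigr)^{1/2}.
\]
Removing the Euler factors at $D_Lq_0qq'$ costs at most
$(|D_L|q_0qq')^n$. Mellin inversion, with the contour moved to real part
$1/2$, therefore gives for $U\ge3$
\[
 \Bigl|\sum_\fn\psi_q(\fn)\psi_{q'}(\fn)e^{-\Norm\fn/U}\Bigr|
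 \le U^{1/2}Q^{Cn^3}\qquad(q\ne q').
\]
For $q=q'$, the sum is at most $U^s\zeta(s)^n\le eU(1+\log U)^n$, where
$s=1+1/\log U$. By duality there is an absolute $C_1$ such that, for
$U\ge Q^{C_1n^3}$,
\begin{equation}\label{eq:sieve}
 \sum_q\Bigl|\sum_{\Norm\fn\le U}a_\fn\psi_q(\fn)\Bigr|^2
 \le CU(1+\log U)^n\sum_\fn|a_\fn|^2.
\end{equation}

\emph{A high moment.}
Let $l$ be the least positive integer with $U=(2P)^l\ge Q^{C_1n^3}$. Put
$\Sigma_q=\sum_p\alpha'_p\psi_q(\mathfrak p)$. The coefficients of
$\Sigma_q^l$ satisfy $\sum|a_\fn|^2\le l!\,P^l$. Thus \eqref{eq:sieve} and
H\"older's inequality give
\[
 \sum_q|\Sigma_q|\le C\sqrt l\,(1+\log U)^n\,PQ^{1-1/(2l)}.
\]
Finally $l\le1+C_1n^3\log Q/\log P$. Hence
$Q^{1/(2l)}\ge\min(P,Q)^{c/n^3}$, and both $l$ and $\log U$ are at most
$Cn^3\log PQ$.
\end{proof}

\section{Ordinary descent in a box}\label{sec:ordinary}

We now let the primes $p_a$ vary independently in short intervals. In this
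section and the next, $X$ is sufficiently large in terms of $E$.

\subsection{Boxes and Frobenius patterns}

Let $\eta\in(0,1/100)$ be a small absolute constant, to be fixed in
Section~\ref{sec:towers}. The constants $C,c$ in
Sections~\ref{sec:ordinary} and~\ref{sec:higher} do not depend on $\eta$. Put
$P_0=\exp((\log X)^\eta)$. A \emph{box of dimension $r$} is the set of
integers $d=mp_1\cdots p_r$, where $m>0$ is fixed and squarefree and $p_a$
runs over the primes in $I_a=(P_a,(1+1/\cL)P_a]$. We require that the $I_a$
are disjoint, that the prime factors of $m$ are at most $P_0$, and that
\begin{equation}\label{eq:box}
\begin{gathered}
 1\le r\le2\cL,\qquad\omega(m)\le4\eta r,\qquad P_0\le P_1<\cdots<P_r\le X,\\
 P_a\ge\tfrac12\exp\bigl((\log X)^{1/4}\bigr)\quad\text{for }a>r/2.
\end{gathered}
\end{equation}
The set $S$ of places dividing $2N_Em\infty$ then has $|S|\le4\eta r+C_E$.

A \emph{cell} is the part of a box with prescribed $(g_1,\ldots,g_r)$. It is
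a product of sets of primes $\cP_a\subset I_a$. The Chebotarev theorem for the
fixed field $K$, with its classical error term, gives
\begin{equation}\label{eq:cellsize}
 |\cP_a|\ge P_a/(\log X)^2.
\end{equation}
Call a cell \emph{balanced} if, in each of the index ranges $(0,r/2]$,
$(r/2,3r/4]$, and $(3r/4,r]$, every conjugacy class of $\Gamma$ occurs with
frequency within a factor $1\pm\delta/10$ of its density. All probabilities
below are uniform.

\begin{lemma}\label{lem:typical}
If $\eta$ is small enough, an element of a box lies in a balanced cell and has
separating factorization with probability $1-O_E(e^{-cr})$.
\end{lemma}

\begin{proof}
The $g_a$ are independent, and each has the Chebotarev distribution up to a
factor $1+o(1)$. Hoeffding's inequality gives the assertion about balance. In
a balanced cell every conjugacy class occurs.

There are at most $2^{C|S|+C_E}$ quadratic extensions $F/K$ unramified outside
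$S$. Each has $\log|D_F|\le(\log X)^{2\eta}$. For fields of bounded degree
with $\log|D_F|\le(\log x)^{1/3}$, the prime ideal theorem \cite{LO} gives
\[
 \sum_{\Norm\fn\le x}\Lambda_F(\fn)
 =x-\frac{x^\beta}\beta+O\bigl(xe^{-c\sqrt{\log x}}\bigr),
\]
where the middle term is present only if there is an exceptional real zero
$\beta$. That term can only decrease the count in an interval. So, for
$a>r/2$, at most a proportion $(1+o(1))/(2|\Gamma|)$ of the primes in $I_a$
split completely in $F$. With probability at least $\delta/3$, therefore,
$p_a$ splits completely in $K$ but not in $F$. The second separation condition
thus fails with probability at most $2^{C\eta r+C_E}(1-\delta/3)^{r/2}$.
\end{proof}

\subsection{The first level}

Fix a cell and a vector $\bv\in\prod_aM^{g_a}$. Let $\cE_j(\bv)$ be the set of
$d$ in the cell for which $\cS_j(Z,d)$ has an element with ramification vector
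$\bv$. Reduction modulo $2^j$ shows that $\cE_{j+1}(\bv)\subset\cE_j(\bv)$.

\begin{proposition}\label{prop:first}
With $N=M/M(\bv)$, one has
\[
 \Pr\cE_1(\bv)\ll_E2^{C\eta r}\prod_{a=1}^r\frac{|N^{g_a}|}{|M^{g_a}|}.
\]
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:presentation} with $\cP=\bigcup\cP_a$. A cocycle
$z$ as in the definition of $\cE_1(\bv)$ has $z(t_{p_a})=v_a$, and vanishes on
the other $t_\ell$. There are $16^\nu\ll_E2^{C\eta r}$ choices for the values
$u_i=z(\gamma_i)$. Fix one choice, and fix lifts $\tilde v_a\in Z$. By
\eqref{eq:local} and \eqref{eq:fox}, the element
\[
 R_a=\sum_iD_{\gamma_i}(y_{p_a})u_i+\sum_bD_{t_{p_b}}(y_{p_a})v_b
 +\eps_d(\sigma_{p_a})v_a+\tfrac12(\sigma_{p_a}-1)\tilde v_a
\]
of $M$ must lie in $(g_a-1)M$, for every $a$.

Choose a set $B$ of at most eight indices such that the elements
$gv_b-v_{b'}$ with $b,b'\in B$ span $M(\bv)$. The probability that the
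conditions with $a\notin B$ all hold is the average of
\begin{equation}\label{eq:fourier}
 \Ex_d\,(-1)^{\sum_{a\notin B}\lambda_a(R_a)}
\end{equation}
over all tuples of $g_a$-invariant linear forms $\lambda_a$ on $M$. The tuples
in which every form kills $M(\bv)$ make up a proportion
$\prod_{a\notin B}|N^{g_a}|/|M^{g_a}|$.

For any other tuple, some $\lambda_a$ takes different values on $gv_b$ and
$v_{b'}$, with $b,b'\in B$. One of these differs from $\lambda_a(v_a)$. We can
therefore choose $b\in B$ and $g$ with $\lambda_a(gv_b+v_a)\ne0$. Fix all the
primes except $p=p_a$ and $q=p_b$. Since $R_b$ is not used, the only part of
the exponent in \eqref{eq:fourier} that depends on both $p$ and $q$ is
\[
 \lambda_a\bigl(D_{t_q}(y_p)v_b\bigr)+\eps_q(\sigma_p)\lambda_a(v_a).
\]
Apply Proposition~\ref{prop:bilinear} with
\[
 L=K,\quad W=M\oplus\F_2,\quad c_q=(D_{t_q}v_b,\eps_q),\quad
 \lambda=(\lambda_a,\lambda_a(v_a)).
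\]
By \eqref{eq:H} and \eqref{eq:cellsize}, the average \eqref{eq:fourier} is at
most $(\log X)^CP_0^{-c}\le16^{-r}$ in absolute value. Each factor
$|N^{g_a}|/|M^{g_a}|$ is at least $1/16$, so the proposition follows.
\end{proof}

\section{Higher reciprocity and successive descents}\label{sec:higher}

This section treats one step of the tower. Reciprocity shows that survival to
the next level forces the value of a single symbol. We then prove that this
symbol is unbiased, even given all the data that govern the earlier levels.

Scale the Weil pairing so that $e:T_1\otimes T_2\to\Z_2(1)$ is onto, and write
$\bar e$ for its reduction modulo $2$. Fix $u_i\in T_i/2T_i$ with
$\bar e(u_1,u_2)=1$, and put
\[
 k=\lfloor\delta r/200\rfloor.
\]
Call $\bv$ \emph{generic} if, among the indices with $g_a=1$, there are $k$ in
$(r/2,3r/4]$ with $v_a=0$, and two in $(3r/4,r]$ with values $(u_1,0)$ and
$(0,u_2)$.

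\begin{theorem}\label{thm:halving}
In any cell, for generic $\bv$ and $1\le j\le k$,
\[
 \Pr\cE_{j+1}(\bv)\le\tfrac12\Pr\cE_j(\bv)+\exp\bigl(-(\log X)^{1/6}\bigr).
\]
\end{theorem}

Let $x_1,\ldots,x_j$ be the primes at $j$ of the indices with $v_a=0$ just
described. Let $q=x_{j+1}$ and $p=x_{j+2}$ be the primes at the indices with
values $(u_1,0)$ and $(0,u_2)$, respectively. It suffices to prove the
inequality with all other primes fixed. Write $d=m'x_1\cdots x_{j+2}$. For the
rest of this section, $S$ is the set of places dividing $2N_Em'\infty$, and
$\cP$ is the union of the $j+2$ sets in which the $x_i$ vary. We use the
presentation of Proposition~\ref{prop:presentation}. It is independent of $d$,
and $\nu,|\cH|\le C\cL$.

\subsection{The descent matrix}

Let $T\in\{T_1,T_2\}$, and write $\rho$ for the untwisted action on $T$. A
vector $\bw\in T^{\nu+j+2}$ defines a cocycle $w_d:\cF\to T^d$. Its values on
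the $\gamma_i$ and the $t_{x_i}$ are the coordinates of $\bw$, and it vanishes
on the other $t_\ell$. Put
\[
 \Lambda_i=w_d(y_{x_i})+
 \frac{\chi_d(\sigma_{x_i})\rho(\sigma_{x_i})-1}2\,w_d(t_{x_i}).
\]
The coefficient is integral because $x_i$ splits completely in $K$. Define a
matrix with entries in $\End T$ by
\[
 A_T(d)\bw=\bigl((w_d(f))_{f\in\cH},\ \Lambda_1,\ldots,\Lambda_{j+2}\bigr).
\]
By \eqref{eq:relator}, $w_d(\fr_{x_i})=2\Lambda_i$, and $w_d(\fr_\ell)=0$ for
the other $\ell\in\cP$. By Proposition~\ref{prop:presentation} and
\eqref{eq:local}, the elements of $\cS_l(T,d)$ are exactly the reductions of
those $w_d$ that satisfy the following conditions modulo $2^l$:
\begin{enumerate}
\item[(i)] $w_d$ vanishes on $\mathcal R$;
\item[(ii)] for $v\in S$, its values on the lifted generators of $G_v$ are
those of a Kummer cocycle;
\item[(iii)] $\Lambda_i=0$ for every $i$.
\end{enumerate}

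View $D_\xi(f)$ as a measure on $\cG$, and define
\begin{equation}\label{eq:theta}
 \Theta(d)=\int_\cG\bar e(gu_1,u_2)\prod_{i=1}^j\eps_{x_i}(g)\;
 dD_{t_q}(y_p)(g)\ \in\F_2.
\end{equation}

\begin{lemma}\label{lem:expansion}
There is a decomposition
\[
 A_T(d)\equiv\sum_{i=1}^{j+2}A_{T,i}(d)+2^jB_T(d)\pmod{2^{j+1}},
\]
in which $A_{T,i}$ does not depend on $x_i$, and $B_T$ is supported on the
rows $\Lambda_i$ and the columns $t_{x_i}$. The entry $B_{pq}$ of $B_{T_1}$ in
row $\Lambda_{j+2}$ and column $t_q$ satisfies
$\bar e(B_{pq}u_1,u_2)=\Theta(d)$.
\end{lemma}

\begin{proof}
By \eqref{eq:fox}, the coefficient of $w_d(\xi)$ in $w_d(f)$ is
\[
 \int\chi_d\rho\;dD_\xi(f)=\sum_{I\subset\{1,\ldots,j+2\}}(-2)^{|I|}
 \int\chi_{m'}\rho\prod_{i\in I}\eps_{x_i}\;dD_\xi(f).
\]
The term indexed by $I$ depends on the $x_i$ with $i\in I$, on one more
variable if $f$ is some $y_{x_i}$, and on one more if $\xi$ is some $t_{x_i}$.
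If it omits a variable, assign it to the corresponding $A_{T,i}$, using the
least such $i$. Otherwise $|I|\ge j$, and the term vanishes modulo $2^{j+1}$
unless $|I|=j$. In that case $f$ and $\xi$ belong to the two variables outside
$I$, and we assign the term to $B_T$. For $f=y_p$ and $\xi=t_q$ this gives
\eqref{eq:theta}.

Expand the second summand of $\Lambda_i$ in the same way, using the quantities
$\eps_{x_{i'}}(\sigma_{x_i})$ with $i'\ne i$. All its terms are integral. The
only one involving every variable has coefficient $\pm2^j$, and it contributes
to a diagonal entry of $B_T$.
\end{proof}

Define the \emph{color} of $d$ to be the following data:
\begin{itemize}
\item the class of each $x_i$ in $\Q_v^\times/\Q_v^{\times2}$, for $v\in S$;
\item the values $\eps_{x_i}(\sigma_p)$ and $\eps_{x_i}(\sigma_q)$, for
$i\le j$;
\item the matrices $A_{T_1,i}(d)$ and $A_{T_2,i}(d)$ modulo $2^{j+1}$, for
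all $i$.
\end{itemize}
There are at most $\exp(C\cL^4)$ colors. Each item omits a variable, since
$j+2\ge3$. The indicator of a color class $\mathcal C$ therefore factors as
\begin{equation}\label{eq:cylinder}
 1_{\mathcal C}=\varphi_1\varphi_2\cdots\varphi_{j+2},
\end{equation}
where $\varphi_i\in\{0,1\}$ does not depend on $x_i$. We put the conditions on
$\eps_{x_i}(\sigma_p)$ into $\varphi_{j+1}$, and those on
$\eps_{x_i}(\sigma_q)$ into $\varphi_{j+2}$.

\subsection{The reciprocity law}

\begin{proposition}\label{prop:reciprocity}
The set $\cE_j(\bv)$ is a union of color classes. For each color class
$\mathcal C$, the symbol $\Theta$ is constant on
$\mathcal C\cap\cE_{j+1}(\bv)$.
\end{proposition}

\begin{proof}
The color determines $A_T(d)$ modulo $2^j$, as well as $\chi_d|_{G_v}$ for
$v\in S$. It therefore determines which vectors $\bw$ satisfy (i)--(iii)
modulo $2^j$. The ramification of such a solution at $x_i$ is a coordinate of
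$\bw$. At a fixed prime $p_a\in S$, it is determined by the values in (ii).
This proves the first assertion.

Now let $d,d'\in\mathcal C\cap\cE_{j+1}(\bv)$. Choose $\bw$ so that $w_{d'}$
reduces to the first component of an element of $\cS_{j+1}(Z,d')$ with
ramification vector $\bv$. Use the same vector with the other twist, and put
$w=w_d\bmod2^{j+1}$. By Lemma~\ref{lem:expansion}, $w$ satisfies (i) and (ii),
and
\[
 \Lambda_i\equiv2^jb_i\pmod{2^{j+1}},\qquad
 b_i=\bigl((B_{T_1}(d)-B_{T_1}(d'))\bw\bigr)_i\in T_1/2T_1.
\]
In particular $w(\fr_{x_i})=2\Lambda_i=0$. So $w$ is a Galois cocycle with
values in $(T_1/2^{j+1}T_1)^d$.

Let $w'\in\cS_{j+1}(T_2,d)$ be the second component of a cocycle with
ramification vector $\bv$. We compute the local invariants of
$w\cup w'\in H^2(\Q,\mu_{2^{j+1}})$. They vanish outside $2N_Ed\infty$, where
both classes are unramified.

At $v\in S$, both cocycles lift to Kummer cocycles. The cup product of the
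lifts lies in $H^2(\Q_v,\Z_2(1))$ and is torsion, by isotropy. This group is
$\Z_2$ for finite $v$ and zero for $v=\infty$, so the invariant vanishes.

At $x_i$, the cocycle $w$ is the sum of two terms. One is the reduction of the
Kummer cocycle $\partial(-w_d(t_{x_i})/2)$, which pairs trivially with $w'$ as
before. The other is the unramified cocycle $\sigma_{x_i}\mapsto2^jb_i$. The
group $G_{x_i}$ acts trivially on $M$, so the formula for the tame Hilbert
symbol gives the invariant $\frac12\bar e(b_i,w'(\tau_{x_i}))$.

Modulo $2$, the value $w'(\tau_{x_i})$ is $u_2$ at $p$ and zero at the other
$x_i$. Since the invariants sum to zero, $\bar e(b_{j+2},u_2)=0$. Modulo $2$,
the coordinate of $\bw$ at $t_{x_i}$ is $u_1$ for $i=j+1$ and zero for the
other $i$. Hence $b_{j+2}=(B_{pq}(d)-B_{pq}(d'))u_1$, and
$\Theta(d)=\Theta(d')$.
\end{proof}

\subsection{Equidistribution of the symbol}

\begin{proposition}\label{prop:unbiased}
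For every color class $\mathcal C$,
\[
 \bigl|\Ex_d1_{\mathcal C}(d)(-1)^{\Theta(d)}\bigr|
 \le\exp\bigl(-(\log X)^{0.19}\bigr).
\]
\end{proposition}

\begin{proof}
Insert \eqref{eq:cylinder}, and apply Cauchy--Schwarz once in each of
$x_1,\ldots,x_j$. The $i$th application replaces $x_i$ by two independent
copies $x_i^0,x_i^1$ and removes the factors coming from $\varphi_i$. The
$2^j$th power of the left side is then at most
\begin{equation}\label{eq:boxnorm}
 \Ex_{x^0,x^1}\Bigl|\Ex_{p,q}\alpha_p\beta_q
 (-1)^{\sum_\omega\Theta(x^\omega,q,p)}\Bigr|.
\end{equation}
Here $\omega$ runs over $\{0,1\}^j$, $x^\omega=(x_i^{\omega_i})_{i\le j}$, and
\[
 \alpha_p=\prod_\omega\varphi_{j+1}(x^\omega,p),\qquad
 \beta_q=\prod_\omega\varphi_{j+2}(x^\omega,q).
\]
By \eqref{eq:box} and \eqref{eq:cellsize}, the tuples with $x_i^0=x_i^1$ for
some $i$ contribute at most $\frac12\exp(-(\log X)^{1/5})$.

For any other tuple, put
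\[
 L=K\Bigl(\sqrt{x_1^0x_1^1},\ldots,\sqrt{x_j^0x_j^1}\Bigr),\qquad
 \Delta=\Gal(L/\Q).
\]
Its degree is $n=2^j|\Gamma|\le(\log X)^{1/100}$. Let $P,Q$ be the lower ends
of the intervals for $p,q$. All $x_i^0,x_i^1$ are at most $Q$, so
\[
 |D_L|\le|D_K|^{2^j}(2Q)^{jn}\le Q^{3n^2}.
\]
If $\alpha_p\ne0$, then $\eps_{x_i^0}(\sigma_p)=\eps_{x_i^1}(\sigma_p)$ for
every $i$, so $p$ splits completely in $L$. The same holds for $q$ if
$\beta_q\ne0$.

Let $W=\F_2[\Delta]$, and let $c_q$ be the image of $D_{t_q}$ in $W$. By
\eqref{eq:theta}, the exponent in \eqref{eq:boxnorm} is $\lambda(c_q(y_p))$,
where
\[
 \lambda(g)=\bar e(gu_1,u_2)\prod_{i=1}^j\eps_{x_i^0x_i^1}(g)\qquad(g\in\Delta).
\]
This form equals $1$ on the element that fixes $K$ and negates all $j$ square
roots. Proposition~\ref{prop:bilinear} thus applies with $\sigma=\sigma'=1$,
$u=1$, and $|\cP_0|=2j$. It bounds the inner average by
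\[
 \exp\bigl(Cn\cL-c(\log X)^{1/4}/n^3\bigr)
 \le\tfrac12\exp\bigl(-(\log X)^{1/5}\bigr).
\]
Taking the $2^j$th root proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:halving}]
By Proposition~\ref{prop:reciprocity}, each color class satisfies
\[
 \Pr\bigl(\mathcal C\cap\cE_{j+1}(\bv)\bigr)\le\tfrac12\Pr\mathcal C+
 \tfrac12\bigl|\Ex_d1_{\mathcal C}(-1)^\Theta\bigr|.
\]
Sum over the at most $\exp(C\cL^4)$ classes that make up $\cE_j(\bv)$, and
apply Proposition~\ref{prop:unbiased}.
\end{proof}

\section{Selmer towers in twist families}\label{sec:towers}

It remains to sum over the ramification vectors, and then to cover almost all
squarefree integers by boxes.

\subsection{Towers in a box}

\begin{theorem}\label{thm:box}
For a sufficiently small absolute $\eta$, and $X$ large in terms of $E$, the
probability that $\Sel_{2^\infty}(E^d)$ contains $(\Z/2^r\Z)^2$, for $d$ in a
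box of dimension $r$, is $O_E(e^{-cr})$.
\end{theorem}

\begin{proof}
We may assume that $r$ is large in terms of $E$, so that $k\ge1$ and
$r\ge k+1+j_0$. By Lemma~\ref{lem:minimal},
Proposition~\ref{prop:admissible}, and Lemma~\ref{lem:typical}, it suffices to
bound
\[
 \sum_{\bv\text{ admissible}}\Pr\cE_{k+1}(\bv)
\]
for each $Z\in\mathcal Z$ and each balanced cell. We divide the sum into three
parts.

\emph{Vectors with $Z(\bv)\ne Z$.}
There are $O(1)$ possibilities for $Z'=Z(\bv)$. Fix one, and put $N=Z/Z'$. The
kernel of $(Z'/2Z')^g\to M$ is $(2Z/2Z')^g\simeq N^g$. By condition (a), the
number of admissible vectors with $Z(\bv)=Z'$ is therefore at most
\[
 16^{|\Gamma|}\prod_a2^{h_{g_a}(Z')}/|N^{g_a}|.
\]
By Proposition~\ref{prop:first}, their contribution is
\[
 \ll_E2^{C\eta r}\prod_a2^{h_{g_a}(Z')-h_{g_a}(Z)}\le2^{C\eta r-\delta r/2}.
\]
For the last step, balance and condition (b) bound the sum of the exponents by
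$r(h(Z')-h(Z))+4\delta r/10\le-\delta r/2$.

\emph{Nongeneric vectors with $Z(\bv)=Z$.}
Put $\mathcal V=\prod_aM^{g_a}$. When $Z(\bv)=Z$,
Proposition~\ref{prop:first} reads
\begin{equation}\label{eq:uniform}
 \Pr\cE_1(\bv)\ll_E2^{C\eta r}/|\mathcal V|.
\end{equation}
Each of the two upper index ranges contains at least $\delta r/5$ indices with
$g_a=1$. For uniformly random $\bv\in\mathcal V$, the coordinates at these
indices are independent and uniform in $M$. The expected number of zeros among
them in $(r/2,3r/4]$ is at least $\delta r/80\ge2k$. By Chernoff's inequality,
the nongeneric vectors form a proportion $O(e^{-cr})$ of $\mathcal V$. Their
contribution is $O_E(2^{C\eta r}e^{-cr})$.

\emph{Generic vectors with $Z(\bv)=Z$.}
Iterating Theorem~\ref{thm:halving} gives
\[
 \Pr\cE_{k+1}(\bv)\le2^{-k}\Pr\cE_1(\bv)+2\exp\bigl(-(\log X)^{1/6}\bigr).
\]
Since $|\mathcal V|\le16^{2\cL}$, the second terms contribute $O(e^{-r})$ in
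total. By \eqref{eq:uniform}, the first terms contribute $O_E(2^{C\eta r-k})$.

The constants in the exponents are absolute and independent of $\eta$. A
sufficiently small $\eta$ makes all three contributions $O_E(e^{-cr})$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We may assume that $X$ is large in terms of $E$. Applying the result also to
$E^{-1}$, we may assume $d>0$. Let $\mathcal N_r(X)$ be the set of positive
squarefree $d\le X$ with $\omega(d)=r$, and write $\Pi_r=\Pi_r(X)$.

We use the classical argument of Hardy and Ramanujan. Let $f$ be
multiplicative with $1\le f(\ell)\le2$ at primes. For $d>\sqrt X$ one has
$\frac12\log X\le\sum_{\ell\mid d}\log\ell$. Summing first over $\ell$ by
Chebyshev's bound gives
\begin{equation}\label{eq:HR}
 \sum_{d\in\mathcal N_r(X)}f(d)\ll\frac X{\log X}\,
 \frac{\bigl(\sum_{\ell\le X}f(\ell)/\ell\bigr)^{r-1}}{(r-1)!},
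\end{equation}
the terms $d\le\sqrt X$ being negligible. Take $f(\ell)=2$ for
$\ell\le\exp((\log X)^\alpha)$ and $f(\ell)=1$ otherwise. Since $r\le2\cL$,
the right side is $O(e^{\alpha r}\Pi_r)$. Thus only
$O((e/4)^{\alpha r}\Pi_r)$ elements have more than $2\alpha r$ prime factors
up to $\exp((\log X)^\alpha)$. Discard these for $\alpha=\eta$ and for
$\alpha=1/4$.

Next discard the $d=d'pq$ with primes $P_0<p<q\le2p$. We count them by the
same argument. The terms with $\ell\mid d'$ contribute
\[
 \ll\Pi_r\sum_{P_0<p<q\le2p}\frac1{pq}\ll\frac{\Pi_r}{\log P_0}.
\]
The terms with $\ell\in\{p,q\}$ contribute
\[
 \ll\frac1{\log X}\sum_{d'}\ \sum_{P_0<p\le\sqrt{X/d'}}p
 \ll\frac X{\log X\log P_0}\sum_{d'\in\mathcal N_{r-2}(X)}\frac1{d'}
 \ll\frac{\Pi_r}{\log P_0}.
\]
Both are acceptable, since $\log P_0=e^{\eta\cL}\ge e^{\eta r/2}$.

Divide $(P_0,\infty)$ at the points $P_0(1+1/\cL)^i$. For each remaining $d$,
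let $m$ be the product of its prime factors up to $P_0$. The other prime
factors lie in distinct intervals. So $d$ belongs to a box satisfying
\eqref{eq:box}, of some dimension $r'$ with $(1-2\eta)r\le r'\le r$. These
boxes are disjoint. They lie in $\mathcal N_r(e^2X)$, which has $O(\Pi_r)$
elements by \eqref{eq:HR}. A group containing $(\Z/2^r\Z)^2$ also contains
$(\Z/2^{r'}\Z)^2$, so Theorem~\ref{thm:box} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $s(E^d)\ge2$, the Selmer group contains $(\Z/2^r\Z)^2$ for every $r$. By
Theorem~\ref{thm:B}, the $d$ with $1\le\omega(d)\le2\cL$ contribute
\[
 \ll_E\sum_{r\ge1}e^{-cr}\Pi_r(X)\le\frac X{(\log X)^{1-e^{-c}}}.
\]
Since $\sum_{d\le X}2^{\omega(d)}\ll X\log X$, the number of $d$ with
$\omega(d)>2\cL$ is $O(X(\log X)^{1-\log4})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
By Monsky \cite{Monsky}, $(-1)^{s(E^d)}$ is the root number of $E^d$. The root
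number depends only on the local squareclasses of $d$ at the places dividing
$2N_E\infty$. It changes when the real class changes and the others are kept
fixed. Each sign therefore occurs for $6X/\pi^2+O_E(\sqrt X)$ squarefree
$|d|\le X$, and Theorem~\ref{thm:A} gives (1).

The twists of $y^2=x^3-x$ in (2) have root number $+1$. Positive rank then
forces corank at least two, which proves (2).

For the parameters in (3), \cite[Theorem 1.1]{LX}, which rests on the central
value formula of Im and Shin, states that
\[
 L(A_{5t},1)=\frac{\sqrt3\,L(A_{15},1)}{16\sqrt t}\,\mathcal D(t)^2,
 \qquad L(A_{15},1)>0.
\]
The values $t=3$ and $t=19$ represent the two possible systems of local
squareclasses at $2,5,\infty$. Since $\mathcal D(3)=4$ and
$\mathcal D(19)=-8$, every $A_{5t}$ has root number $+1$. Outside the
exceptional set of Theorem~\ref{thm:A} we thus have $s(A_{5t})=0$. Then
$A_{5t}$ has rank zero, so $10t$ is not $3/5$ congruent. Finally, Burungale and
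Tian \cite{BT} prove that $s(E)=0$ implies $L(E,1)\ne0$ whenever
$\Q(E[2])/\Q$ is abelian. This applies to $A_{5t}$ and gives
$\mathcal D(t)\ne0$.
\end{proof}

\subsection{Remaining problems}

The proof spends one prime factor of $d$ on each level of the tower. It
therefore gives no information when the number of prime factors is small.

\begin{problem}
Prove that $s(E^p)\le1$ for a set of primes $p$ of density one.
\end{problem}

Theorem~\ref{thm:A} with any exponent $c>1$ would imply this. A second
question concerns the finer statistics, which our upper bounds do not address.

\begin{problem}
For the curves $A_m$, obtain Smith's distribution of the full Selmer tower
with an error $O((\log X)^{-c})$ in total variation.
\end{problem}

\end{document}
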